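\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[A sharp threshold for control sets]{A Sharp Geometric Threshold for Single-Control Null Controllability of Stochastic Parabolic Equations and Its Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which measurable sets $G$ allow one drift control to steer every stochastic parabolic equation with bounded adapted coefficients to zero. Suppose the least measure of $G$ in a ball of radius $r$ behaves like $\exp(-r^{-\nu})$. If $\nu<2$, all these equations are null controllable and their backward adjoints are observable, even with a merely measurable random principal part. Such sets can have arbitrarily small measure. If $\nu>2$, one fixed stochastic heat equation is not null controllable in any time. For $\nu<2$ the sharp exponent of the small-time cost is $\nu/(2-\nu)$. At $\nu=2$ we give a necessary and sufficient integral test for sets that thin out at a point. As an application, the optimal actuator location problem is shown to have the same value as its relaxation.
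\end{abstract}

\maketitle

\section{Introduction}

The heat equation is null controllable from every set of positive measure \cite{AEWZ}. For stochastic heat equations with one control in the drift, the problem goes back to Barbu, R\u{a}\c{s}canu and Tessitore \cite{BRT}. Tang and Zhang \cite{TZ} handle general coefficients, but use a second control acting on the whole diffusion term. With one control and a noise coefficient independent of the space variable, null controllability is due to L\"u \cite{Lu} for open sets and to Yang and Zhong \cite{YZ} for measurable sets. Analytic noise coefficients on the torus were recently treated in \cite{LW,LiuWu,HP}. L\"u and Zhang \cite[\S12.2]{LZ} conjectured that any open set works for all bounded adapted coefficients. Huang and Liu \cite{HL} disproved this with a smooth coefficient supported in a ball that the control set misses.

The positive results above restrict the noise. This paper keeps the general coefficients and asks for which \emph{sets} the conjecture is true. We find that the answer is governed by how little of the set a small ball can contain, and we determine the critical exponent and the exponent of the cost. We know of no earlier single-control result for general bounded coefficients from a set of less than full measure. As an application, we solve the relaxed actuator location problem of \cite{YZ} for general lower order coefficients and show that it has no relaxation gap.

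We first fix the setting. Let $D\subset\R^d$ be a bounded Lipschitz domain, and let $G\subseteq D$ and $E\subseteq[0,T]$ be measurable. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(D)$, and $\|\cdot\|_G$ for the norm of $L^2(G)$. Let $(w_j)$ be a finite or infinite sequence of independent Brownian motions on a stochastic basis $(\Omega,\cF,\{\cF_t\},\mathbb P)$ with the usual conditions. Consider
\begin{equation}\label{eq:main}
\begin{cases}
dy=\big[\dv(A\nabla y)+a_1\cdot\nabla y+a_2y+\chi_E\chi_Gu\big]dt+\sum_jb_jy\,dw_j,\\
y|_{\partial D}=0,\qquad y(0)=y_0\in L^2(\Omega,\cF_0;L^2(D)).
\end{cases}
\end{equation}
The coefficients are progressively measurable random fields, $A$ is symmetric, and
\begin{equation}\label{eq:M}
M^{-1}I\le A\le MI,\qquad |a_1|+|a_2|+\Big(\sum_jb_j^2\Big)^{1/2}\le M .
\end{equation}
Controls belong to $L^2_\cF(0,T;L^2(D))$, the space of progressively measurable processes with $\E\int_0^T\|u\|^2dt<\infty$. Solutions are variational; see \cite[Chapter 4]{LiuR} for well-posedness and It\^o's formula. When the filtration is generated by $(w_j)$, the adjoint equation is
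\begin{equation}\label{eq:adj}
dz=-\Big[\dv(A\nabla z-a_1z)+a_2z+\sum_jb_jZ_j\Big]dt+\sum_jZ_j\,dw_j,\qquad z|_{\partial D}=0 .
\end{equation}
We measure the sparsity of $G$ by
\[
h(r)=\sup_{x\in D}\,\log^+\frac1{|G\cap B_r(x)|}\in[0,\infty],\qquad
\nu(G)=\limsup_{r\to0}\frac{\log h(r)}{\log(1/r)} .
\]
Every value in $(0,\infty)$ is the index $\nu(G)$ of an open set of arbitrarily small measure (see the Appendix).

Our first theorem is the positive one.

\begin{theorem}\label{thm:pos}
Suppose that $|E|>0$ and
\begin{equation}\label{eq:dini}
\int_0^1r\,h(r)\,dr<\infty .
\end{equation}
There is $C=C(D,M,T,h,|E|)$ such that, for all coefficients satisfying \eqref{eq:M}, every solution of \eqref{eq:adj} satisfies
\begin{equation}\label{eq:obs}
\E\|z(0)\|^2\le C\Big(\int_E\big(\E\|z(t)\|_G^2\big)^{1/2}dt\Big)^2,
\end{equation}
and every $y_0$ in \eqref{eq:main} is steered to $y(T)=0$ by a control with
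\begin{equation}\label{eq:cost}
\E\|u\|^2_{L^\infty(0,T;L^2(D))}\le C\,\E\|y_0\|^2 .
\end{equation}
The control is a linear feedback that depends on the coefficients only through $M$. If $h(r)\le Lr^{-\nu}$ on $(0,1)$ with $0<\nu<2$, one can take
\begin{equation}\label{eq:rate}
C=\exp\big(C'|E|^{-\nu/(2-\nu)}\big),\qquad C'=C'(D,M,T,L,\nu).
\end{equation}
\end{theorem}

Sharpness is shown by equations that do not depend on $G$. Fix an open cube containing $\overline D$. Let $e_1,e_2,\dots$ be its normalized Dirichlet eigenfunctions (products of sines), ordered by eigenvalue. The Appendix constructs disjoint Borel sets $S_j\subset\R$ with
\begin{equation}\label{eq:Sj}
|S_j\cap I|\ge\frac{|I|}{16n^2j^2}\quad\text{for all $j,n\ge1$ and all intervals $I$ of length $2^{-n}$}.
\end{equation}
Fix $\sigma>1/2$ and $\e_0>0$. A \emph{test equation} is \eqref{eq:main} with $A=I$, $a_1=0$, $a_2=0$, $E=[0,T]$ and one of the following noises:
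\begin{itemize}
\item[(I)] $b_j(x)=\e_0j^{-\sigma}e_j(x)$ for $j\ge1$;
\item[(II)] a single Brownian motion, with $b(t,x)=\e_0\sum_j\chi_{S_j}(t)j^{-\sigma}e_j(x)$.
\end{itemize}
Case (I) is the usual stochastic heat equation with coloured noise. Case (II) belongs to the class in \cite{LZ}. Its coefficient is deterministic, and can be made uniformly small in any $C^k(\overline D)$ by the choice of $\sigma$ and $\e_0$. For a test equation, let $N_T(G)\in[0,\infty]$ be the infimum of $\E\int_0^T\|u\|^2dt$ over the controls that steer $y_0\equiv1$ to zero at time $T$.

\begin{theorem}\label{thm:neg}
For each test equation there are $C,r_0>0$ such that, for all measurable $G$, all $T>0$ and all $r\in(0,r_0)$,
\begin{equation}\label{eq:lower}
\log N_T(G)\ge h(r)-CT\,\frac{\log^2r}{r^2}-C\log\frac1r .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
If $\nu(G)<2$, every equation \eqref{eq:main} with $|E|>0$ is null controllable. If $\nu(G)>2$, no test equation is null controllable in any time. For every measurable $G$ and every test equation,
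\[
\limsup_{T\to0}\frac{\log^+\log^+N_T(G)}{\log(1/T)}=
\begin{cases}\dfrac{\nu(G)}{2-\nu(G)},&\nu(G)<2,\\[6pt] \infty,&\nu(G)\ge2.\end{cases}
\]
\end{corollary}

In particular, all the equations are null controllable with a cost $\exp(CT^{-q})$, for some $q$, if and only if $\nu(G)<2$.

Both behaviours occur at $\nu(G)=2$. We do not have a criterion for arbitrary sets of this index, but we have one for sets that degenerate at a point. Let $x_0\in D$, and let $H:(0,1)\to(0,\infty)$ be nonincreasing with $H(r)\ge1/r$. We say that $G$ \emph{thins out at rate $H$} if, for some $L\ge1$ and all small $r$,
\begin{equation}\label{eq:thin}
|G\cap B_r(x_0)|\le e^{-H(r)},\qquad
|G\cap B_{r^2}(x)|\ge e^{-LH(r/L)}\quad\forall x\in D\setminus B_r(x_0).
\end{equation}
Such sets exist for every $H$ (see the Appendix).

\begin{theorem}\label{thm:crit}
Let $G$ thin out at rate $H$, and let $E=[0,T]$. If
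\begin{equation}\label{eq:test}
\int_0^{1/2}\frac{rH(r)}{\log^2r}\,dr<\infty,
\end{equation}
then every equation \eqref{eq:main} with $A=I$ is null controllable in every time. If the integral diverges, then $N_T(G)=\infty$ for every test equation and every $T$.
\end{theorem}

For example, if $H(r)=r^{-2}\log^q(1/r)$ near $0$, null controllability holds exactly when $q<1$.

Several ideas come from earlier work. Sets that are thick at all small scales, with exponentially small density, are used by Alphonse and Koenig \cite{AK} for weakly dissipative deterministic equations. Stabilization by local averages or by many small actuators appears in \cite{AT,AHR}. Passing from rapid decay to null controllability over shrinking time intervals follows \cite{LR,Xiang}. Our lower bound rests on It\^o's isometry and the Gaussian decay of the heat kernel, as does the example of \cite{HL}. The two new tools are a contraction estimate in $L^1(D;L^2(\Omega))$, which needs no unique continuation, and a propagation of smallness inequality generated by the noise, which holds in all small balls for one fixed equation.

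Section \ref{sec:pos} proves Theorem \ref{thm:pos}. Section \ref{sec:neg} proves Theorems \ref{thm:neg} and \ref{thm:crit} and Corollary \ref{cor}. Section \ref{sec:act} treats actuator location. The Appendix constructs the sets used above.

\section{Observability Inequality and Null Controllability}\label{sec:pos}

For $g\in L^2(\Omega\times D)$ put
\[
\|g\|_\Omega=(\E\|g\|^2)^{1/2},\qquad \|g\|_*=\int_D\big(\E g(x)^2\big)^{1/2}dx\le|D|^{1/2}\|g\|_\Omega .
\]
For $\cF_s$-measurable $g$, let $S(t,s)g$ be the uncontrolled solution of \eqref{eq:main} with $y(s)=g$. Let $U(t,s)g$ be the solution with $a_1$, $a_2$ and all $b_j$ set to zero. By linearity, an adapted force $f$ in the drift adds $\int_s^tS(t,s')f(s')\,ds'$ to the solution. Constants in the three lemmas below depend only on $D$ and $M$.

For each sample point, $U(t,s)$ has a kernel $\Gamma(t,x;s,\xi)$. We recall Aronson's bound \cite{Ar}, together with the De Giorgi--Nash estimate up to the boundary \cite[Chapter III, \S10]{LSU} applied in the variables $(s,\xi)$.

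\begin{lemma}\label{lem:nash}
There are $C>0$ and $\mu\in(0,1)$ such that, with $\Phi_\tau(x)=C\tau^{-d/2}e^{-|x|^2/(C\tau)}$ and $0<t-s\le1$,
\[
0\le\Gamma(t,x;s,\xi)\le\Phi_{t-s}(x-\xi).
\]
Moreover, if $s'\ge s$, $\xi,\xi'\in D$ and $\varrho=|\xi-\xi'|+\sqrt{s'-s}\le\frac12\sqrt{t-s}$, then
\[
|\Gamma(t,x;s,\xi)-\Gamma(t,x;s',\xi')|\le\big(\varrho/\sqrt{t-s}\big)^\mu\,\Phi_{t-s}(x-\xi).
\]
\end{lemma}

Since $\Phi$ is deterministic, Minkowski's inequality gives
\begin{equation}\label{eq:mink}
\|U(t,s)g(x)\|_{L^2(\Omega)}\le\int_D\Phi_{t-s}(x-\xi)\|g(\xi)\|_{L^2(\Omega)}d\xi .
\end{equation}
Hence $\|U(t,s)g\|_*\le C\|g\|_*$ and $\|U(t,s)g\|_\Omega\le C(t-s)^{-d/4}\|g\|_*$.

The next lemma shows that, in the norm $\|\cdot\|_*$, the noise and the lower order terms are negligible over short times.

\begin{lemma}\label{lem:pert}
There is $\tau_0\in(0,1]$ such that, for $0<t-s\le\tau_0$,
\[
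\|S(t,s)g-U(t,s)g\|_*\le C\sqrt{t-s}\,\|g\|_* .
\]
\end{lemma}

\begin{proof}
For $0<\rho\le1$ let $\mathcal Q_\rho$ be the grid of cubes $\rho(k+[0,1)^d)$, $k\in\Z^d$, and set
\[
\|g\|_{(\rho)}=\sum_{Q\in\mathcal Q_\rho}\rho^{d/2}\|\chi_Qg\|_\Omega .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:amal}
\|g\|_*\le\|g\|_{(\rho)}\le C\|g\|_\Omega,\qquad \|g\|_{(\rho)}\le2^{d/2}\|g\|_{(\rho/2)} .
\end{equation}
Taking the supremum over each cube in \eqref{eq:mink} gives
\begin{equation}\label{eq:smooth}
\|U(t,s)g\|_{(\rho)}\le C\|g\|_*\qquad\text{if }\rho^2/2\le t-s\le\rho^2 .
\end{equation}
We claim that
\begin{equation}\label{eq:onestep}
\|(S-U)(t,s)g\|_{(\rho)}\le C\rho\,\|g\|_{(\rho)}\qquad\text{if }0\le t-s\le\rho^2 .
\end{equation}
By linearity we may assume that $g$ is supported in one cube $Q$. Put $\Psi=e^{\operatorname{dist}(\cdot,Q)/\rho}$, $y=S(\cdot,s)g$ and $v=y-U(\cdot,s)g$. Then $v(s)=0$ and
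\[
dv=[\dv(A\nabla v)+a_1\cdot\nabla y+a_2y]\,dt+\sum_jb_jy\,dw_j .
\]
Since $|\nabla\Psi|\le\Psi/\rho$, It\^o's formula and Young's inequality give
\begin{gather*}
\tfrac{d}{dt}\|\Psi y\|_\Omega^2+M^{-1}\|\Psi\nabla y\|_\Omega^2\le C\rho^{-2}\|\Psi y\|_\Omega^2,\\
\tfrac{d}{dt}\|\Psi v\|_\Omega^2\le C\rho^{-2}\|\Psi v\|_\Omega^2+C\rho^2\|\Psi\nabla y\|_\Omega^2+C\|\Psi y\|_\Omega^2 .
\end{gather*}
By Gronwall's lemma, $\|\Psi v(t)\|_\Omega\le C\rho\|g\|_\Omega$. As $\sum_{Q'\in\mathcal Q_\rho}\sup_{Q'}\Psi^{-2}\le C$, we have $\|v\|_{(\rho)}\le C\rho^{d/2}\|\Psi v\|_\Omega$. This proves \eqref{eq:onestep}.

Now put $\rho_j=2^{-j}\sqrt{t-s}$, $s_j=s+\rho_j^2$, $g_j=S(s_j,s)g$ and $v_j=(S-U)(s_j,s_{j+1})g_{j+1}$, for $j\ge0$. Since $g_j-U(s_j,s)g\to0$ in $L^2(\Omega\times D)$, telescoping gives
\begin{equation}\label{eq:tele}
g_i=U(s_i,s)g+v_i+\sum_{j>i}U(s_i,s_j)v_j .
\end{equation}
By \eqref{eq:amal}, the number $\Lambda=\sup_j\|g_j\|_{(\rho_j)}$ is finite. By \eqref{eq:amal} and \eqref{eq:onestep}, $\|v_j\|_*\le\|v_j\|_{(\rho_j)}\le C\rho_j\Lambda$. Applying \eqref{eq:smooth} in \eqref{eq:tele}, we get $\Lambda\le C\|g\|_*+C\rho_0\Lambda$. So $\Lambda\le C\|g\|_*$ if $\tau_0$ is small. Finally, \eqref{eq:tele} with $i=0$ gives $\|g_0-U(t,s)g\|_*\le C\rho_0\Lambda$.
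\end{proof}

By iteration there is $C_T\ge1$ such that
\begin{equation}\label{eq:CT}
\|S(t,s)g\|_*\le C_T\|g\|_*\qquad(0\le s\le t\le T).
\end{equation}

The feedback moves the mass of each small cube onto a nearby piece of $G$. For each $Q\in\mathcal Q_\rho$ meeting $D$, fix $x_Q\in Q\cap D$ and put $G_Q=G\cap B_\rho(x_Q)$. If $h(\rho)<\infty$, define
\[
P_\rho g=\sum_Q\Big(\int_{Q\cap D}g\,dx\Big)\frac{\chi_{G_Q}}{|G_Q|}.
\]

\begin{lemma}\label{lem:P}
We have $\|P_\rho g\|_*\le\|g\|_*$ and $\|P_\rho g\|_\Omega\le\max_Q|G_Q|^{-1/2}\|g\|_*$, where the maximum is over the cubes on which $g$ does not vanish identically. If $s\le s'\le s+\rho^2$ and $4(\sqrt d+2)^2\rho^2\le t-s\le1$, then
\[
\|U(t,s)g-U(t,s')P_\rho g\|_*\le C\big(\rho/\sqrt{t-s}\big)^\mu\|g\|_* .
\]
\end{lemma}

\begin{proof}
The first two bounds follow from Minkowski's inequality. The difference in the third equals, at the point $x$,
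\[
\sum_Q\int_{Q\cap D}\frac{g(\xi)}{|G_Q|}\int_{G_Q}\big[\Gamma(t,x;s,\xi)-\Gamma(t,x;s',\xi')\big]d\xi'\,d\xi .
\]
Here $|\xi-\xi'|\le(\sqrt d+1)\rho$. Apply Lemma \ref{lem:nash} and argue as in \eqref{eq:mink}.
\end{proof}

\begin{proposition}\label{prop:step}
There are $K\ge1$ and $\rho_*>0$, depending only on $D,M,T$, with the following property. Let $\rho\le\rho_*$ with $h(\rho)<\infty$, and let $I\subseteq E\cap(t,t+\rho^2)$ have positive measure. On $(t,t+K\rho^2)$ use the control $u(s)=-|I|^{-1}\chi_I(s)P_\rho y(t)$. Then
\[
\|y(t+K\rho^2)\|_*\le e^{-2}C_T^{-1}\|y(t)\|_* .
\]
\end{proposition}

\begin{proof}
With $t'=t+K\rho^2$ and $g=y(t)$,
\begin{align*}
y(t')={}&(S-U)(t',t)g-\frac1{|I|}\int_I(S-U)(t',s)P_\rho g\,ds\\
&+\frac1{|I|}\int_I\big[U(t',t)g-U(t',s)P_\rho g\big]ds .
\end{align*}
Lemmas \ref{lem:pert} and \ref{lem:P} give $\|y(t')\|_*\le C(\sqrt K\rho+K^{-\mu/2})\|g\|_*$. Choose $K$ large and then $\rho_*$ small.
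\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
Set $h_n=\lceil h(2^{-n})\rceil+2n$. Since $h$ is nonincreasing, \eqref{eq:dini} gives $\sum4^{-n}h_n<\infty$. Let $n_0\ge1$ be the least integer with
\begin{equation}\label{eq:n0}
2^{-n_0}\le\rho_*,\qquad K\sum_{n\ge n_0}4^{-n}h_{n+1}\le|E|/4 .
\end{equation}
For $n=n_0,n_0+1,\dots$, stage $n$ consists of $h_{n+1}$ steps of Proposition \ref{prop:step} with $\rho=2^{-n}$. Number all the steps consecutively by $k=0,1,\dots$, and let $\rho_k$ be the scale of step $k$.

The steps are placed in time as follows. Put $\delta=|E|/(4T)$. Starting from the end of the previous step, or from $0$, scan consecutive intervals of length $\rho_k^2$. Reject those in which $E$ has relative measure less than $\delta$, and leave the control equal to zero on them. Begin step $k$ at the first interval $(t_k,t_k+\rho_k^2)$ that is not rejected, with $I=E\cap(t_k,t_k+\rho_k^2)$.

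Every scan stops. Otherwise $[0,T]$ would be covered by steps and rejected intervals. The rejected intervals that meet $[0,T]$ are disjoint and lie in $[0,2T]$, so \eqref{eq:n0} would give $|E|\le|E|/4+2T\delta<|E|$. Thus $t_k$ increases to some $t_\infty\le\sup E$. Set $u=0$ after $t_\infty$.

Proposition \ref{prop:step} and \eqref{eq:CT} give $\|y(t_k)\|_*\le C_Te^{-2k}\|y_0\|_*$. If step $k$ lies in stage $n$, then either $n=n_0$ or $k\ge h_n$, so $h_n\le h_{n_0}+k$. By Lemma \ref{lem:P}, the $L^2(\Omega)$ norm of $\sup_s\|u(s)\|$ over this step is at most
\[
\delta^{-1}4^ne^{h(2^{-n})/2}\|y(t_k)\|_*\le\delta^{-1}C_Te^{h_{n_0}-k}\|y_0\|_* .
\]
Summing over $k$ gives \eqref{eq:cost} with $C=4|D|\delta^{-2}C_T^2e^{2h_{n_0}}$. The solution is therefore continuous in $L^2(\Omega\times D)$. Since $\|y(t_k)\|_*\to0$, it vanishes from time $t_\infty$ on.

If $h(r)\le Lr^{-\nu}$, then $h_n\le C2^{\nu n}$, and \eqref{eq:n0} gives $2^{n_0}\le C|E|^{-1/(2-\nu)}$. This yields \eqref{eq:rate}.

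Finally, let $z$ solve \eqref{eq:adj} and take $y_0=z(0)$. It\^o's formula for $(y,z)$ gives
\[
\E\|z(0)\|^2=-\E\int_E(u,\chi_Gz)\,dt\le C^{1/2}\|z(0)\|_\Omega\int_E\|\chi_Gz(t)\|_\Omega\,dt,
\]
which is \eqref{eq:obs}.
\end{proof}

\begin{remark}
The same feedback controls semilinear equations. Replace $a_1\cdot\nabla y+a_2y$ and $(b_jy)$ by progressively measurable functions of $(y,\nabla y)$ and of $y$, respectively, which are uniformly Lipschitz and vanish at zero. The closed-loop solution exists step by step. Taking difference quotients shows that it solves \eqref{eq:main} with bounded adapted coefficients, so it reaches zero with the estimate \eqref{eq:cost}.
\end{remark}

\begin{remark}
For $d\ge3$ and $M$ large, the hypothesis $h(r)\le Lr^{-\nu}$ is also necessary for \eqref{eq:obs} to hold with \eqref{eq:rate} for all coefficients and all $E$. Indeed, Filonov \cite{Fi} constructs a bounded uniformly elliptic $A$ and $0\ne\phi\in C_c^\infty(\R^d)$ with $-\dv(A\nabla\phi)=\lambda\phi$. Rescale them so that $\phi$ is supported in a ball $B_r\subset D$. Testing \eqref{eq:obs} with the resulting separated solution and $E=[0,r^{2-\nu}]$ gives $|G\cap B_r|\ge\exp(-Cr^{-\nu})$. This implies the bound on $h$, because $D$ is Lipschitz. So the classical constant $e^{C/|E|}$ holds for all equations exactly when $|G\cap B_r(x)|\ge e^{-L/r}$ for some $L$.
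\end{remark}

\section{Sharpness of the Threshold}\label{sec:neg}

\subsection{Propagation of smallness by the noise}

Fix a test equation and an even integer $p>d(\sigma+3)$. Constants in this subsection depend only on these. Let $f\in L^2_\cF(0,T;L^2(D))$, and let $y$ solve
\[
dy=(\Delta y+f)\,dt+\sum_jb_jy\,dw_j,\qquad y(T)=0 .
\]
Extend $y$ and $f$ by zero for $t>T$. All balls $B_R$ have a common centre, and $\mathcal T_R$ denotes the set of $\psi\in C_c^\infty(B_R)$ with $\|\psi\|_{C^p}\le1$. Define
\[
Y(R,t)=\sup_{\psi\in\mathcal T_R}\Big(\E\int_t^\infty(y,\psi)^2ds\Big)^{1/2},\qquad
F(R)=\Big(\E\int_0^T\|f\|_{L^1(B_R)}^2ds\Big)^{1/2}.
\]
The following inequality involves the force only inside one ball. It holds however large the force and the state are elsewhere.

\begin{proposition}\label{prop:key}
There are $\kappa\in(1,2)$ and $C_*,r_*>0$ such that, if $r\le r_*$, $B_{2r}\subset D$ and $0\le t_0\le t_1$, then
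\[
Y(\kappa r,t_0)\le r^{-C_*}\exp\Big(C_*(t_1-t_0)\frac{\log^2r}{r^2}\Big)\big(Y(r,t_1)+F(2r)\big).
\]
\end{proposition}

For the proof, fix $r\le1/2$, $t_0$, $t_1$ and a parameter $\lambda\ge0$. Put $\gamma(t)=e^{\lambda(\min\{t,t_1\}-t_0)}$ for $t\in\R$. For a real process $\xi$ and $\tau\ge0$, write
\[
[\xi]_\tau=\Big(\E\int_{t_0}^\infty\gamma(t-\tau)^2\xi(t)^2dt\Big)^{1/2},\qquad[\xi]=[\xi]_0 .
\]
For $R\le2r$ set
\[
X_\tau(R)=\sup_{\psi\in\mathcal T_R}[(y,\psi)]_\tau,\qquad X(R)=X_0(R),\qquad F_\gamma=\big[\|f\|_{L^1(B_{2r})}\big].
\]
These numbers are finite, and $X_\tau\le X$. The intensity of the martingale part of $(y,\varphi)$ is
\[
q_\varphi(t)=\Big(\sum_j(y(t),b_j(t)\varphi)^2\Big)^{1/2}.
\]
We first show that $q_\varphi$ controls the pairing of $y$ with every smooth multiple of $\varphi$.

\begin{lemma}\label{lem:nondeg}
For $R\le2r$, $\varphi\in C_c^\infty(B_R)$, $\psi\in C_c^\infty(D)$ and $0<\e\le1/2$,
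\[
[(y,\psi\varphi)]\le C\|\psi\|_{C^p}\Big(\log(1/\e)\,[q_\varphi]+\e\|\varphi\|_{C^{p+2}}\big(X(R)+F_\gamma\big)\Big).
\]
\end{lemma}

\begin{proof}
The eigenvalue of $e_j$ is comparable to $j^{2/d}$. Hence $\|e_j\|_{C^n}\le C_nj^{n/d}$, and $\psi=\sum\psi_je_j$ with $|\psi_j|\le Cj^{-p/d}\|\psi\|_{C^p}$. Put $\xi_j=(y,e_j\varphi)$. Since $p/d>\sigma+3$, it suffices to show that
\begin{equation}\label{eq:xij}
[\xi_j]\le Cj^{\sigma+2}\log(1/\e)[q_\varphi]+C\e\|\varphi\|_{C^{p+2}}\big(X(R)+F_\gamma\big).
\end{equation}
In case (I), $|\xi_j|\le\e_0^{-1}j^\sigma q_\varphi$ at all times, and \eqref{eq:xij} follows.

In case (II) this inequality holds for $t\in S_j$. Let $n$ be the least integer with $\eta:=2^{-n}\le\e j^{-(p+2)/d}$, so that $1\le n\le Cj\log(1/\e)$. For $t<t'$,
\[
\xi_j(t)=\E\Big(\xi_j(t')-\int_t^{t'}\vartheta\,ds\,\Big|\,\cF_t\Big),\qquad
\vartheta=(y,\Delta(e_j\varphi))+(f,e_j\varphi).
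\]
Square this identity and average over $t'\in S_j\cap(t,t+\eta)$. By \eqref{eq:Sj},
\[
\E\xi_j(t)^2\le\frac{32n^2j^2}{\eta}\int_t^{t+\eta}\chi_{S_j}\E\xi_j^2\,ds+2\eta\int_t^{t+\eta}\E\vartheta^2ds .
\]
As $\gamma$ is nondecreasing, it follows that $[\xi_j]^2\le32n^2j^2[\chi_{S_j}\xi_j]^2+2\eta^2[\vartheta]^2$. Since $[\vartheta]\le Cj^{(p+2)/d}\|\varphi\|_{C^{p+2}}(X(R)+F_\gamma)$, we obtain \eqref{eq:xij}.
\end{proof}

The next lemma is an inequality between three balls. Its loss does not depend on $m$, while its gain is Gaussian in $m$.

\begin{lemma}\label{lem:three}
There is $C_0\ge1$ with the following property. Let $4\le m\le\ell$, $\delta=e^{-\ell}$ and $\tau=\delta^2/\ell$. If $R\ge2\delta$, $R+m\delta\le2r$ and $\lambda\le e^{4\ell}$, then
\[
X(R+\delta)\le e^{C_0\ell}\Big(X_\tau(R)+e^{-m^2\ell/32}X(R+m\delta)+F_\gamma\Big).
\]
\end{lemma}

\begin{proof}
No constant below depends on $m$ or $\ell$. Write $\e=e^{-m^2\ell/32}$. Choose cutoffs $\phi\in C_c^\infty(B_R)$ and $\zeta\in C_c^\infty(B_{R+m\delta})$ with values in $[0,1]$ and derivatives of order $n$ bounded by $C_n\delta^{-n}$, such that $\phi=1$ on $B_{R-\delta}$ and $\zeta=1$ on $B_{R+(m-1)\delta}$. For $0\le s\le\tau$, let $v_s=e^{s\Delta}\phi$ be the heat flow on $\R^d$, and put
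\[
\varphi_s=\zeta v_s,\qquad k_s=(\Delta-\partial_s)\varphi_s=2\nabla\zeta\cdot\nabla v_s+v_s\Delta\zeta .
\]
The supports of $\nabla\zeta$ and $\phi$ are at least $m\delta/2$ apart. The heat kernel at time $s\le\tau$ has mass at most $2^{d/2}\e$ outside the ball of radius $m\delta/2$. Therefore
\begin{equation}\label{eq:phik}
\|v_s\|_{C^{p+2}}+\|\varphi_s\|_{C^{p+2}}\le e^{C\ell},\qquad\|k_s\|_{C^p}\le e^{C\ell}\e .
\end{equation}
Each point of $B_{R+\delta}$ lies within distance $4\delta$ of all points of some ball of radius $\delta$ on which $\phi=1$. Hence
\begin{equation}\label{eq:vlow}
v_s\ge C^{-1}e^{-8\ell}\quad\text{on }B_{R+\delta},\qquad\tau/2\le s\le\tau .
\end{equation}

Let $t>t_0$ and $\tau_t=\min\{\tau,t-t_0\}$, and put $\vartheta_s=(y,k_s)+(f,\varphi_s)$. Apply It\^o's formula to $t'\mapsto(y(t'),\varphi_{t-t'})$ on $[t-\tau_t,t]$. The stochastic integral is orthogonal to the initial value, so It\^o's isometry gives
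\[
\E\int_0^{\tau_t}q_{\varphi_s}(t-s)^2ds\le\E\Big|(y(t),\phi)-\int_0^{\tau_t}\vartheta_s(t-s)\,ds\Big|^2 .
\]
Multiply by $\gamma(t-\tau)^2$ and integrate over $t>t_0$. By Fubini's theorem, Minkowski's inequality and \eqref{eq:phik},
\[
\Big(\int_0^\tau[q_{\varphi_s}]_{\tau-s}^2\,ds\Big)^{1/2}\le[(y,\phi)]_\tau+\int_0^\tau[\vartheta_s]\,ds\le e^{C\ell}\mathcal R,
\]
where $\mathcal R=X_\tau(R)+\e X(R+m\delta)+F_\gamma$. For $s\in[\tau-e^{-4\ell},\tau]\subset[\tau/2,\tau]$ we have $[\cdot]_{\tau-s}\ge e^{-1}[\cdot]$, because $\lambda\le e^{4\ell}$. So some $s$ in this interval satisfies $[q_{\varphi_s}]\le e^{C\ell}\mathcal R$.

Let $\psi\in\mathcal T_{R+\delta}$. Then $\psi=(\psi/v_s)\varphi_s$, and $\|\psi/v_s\|_{C^p}\le e^{C\ell}$ by \eqref{eq:phik} and \eqref{eq:vlow}. Since $\log(1/\e)\le\ell^3$, Lemma \ref{lem:nondeg} on $B_{R+m\delta}$ gives $[(y,\psi)]\le e^{C\ell}\mathcal R$.
\end{proof}

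\begin{proof}[Proof of Proposition \ref{prop:key}]
Fix an integer $m\ge128(C_0+1)$. For $k\ge0$ define
\[
\delta_k=\frac r{4m}2^{-k/(2m)},\qquad\ell_k=\log\frac1{\delta_k},\qquad R_0=r,\qquad R_{k+1}=R_k+\delta_k .
\]
Then $R_k+m\delta_k\le R_{k+2m}\le2r$. Put $\tau_k=\delta_k^2/\ell_k$ and choose $\lambda=(C_0+1)\ell_0/\tau_0$. For $r$ small we have $\ell_0\ge m$, $\ell_{k+2m}\le2\ell_k$ and $\lambda\le e^{4\ell_0}$, so Lemma \ref{lem:three} applies for every $k$. Set
\[
c_0=1,\qquad c_{k+1}=e^{-(C_0+1)\ell_k}c_k,\qquad\Xi=\sup_{k\ge1}c_kX(R_k)\le X(2r)<\infty,
\]
and put $\mathcal R_0=\gamma(t_1)(Y(r,t_1)+F(2r))$. By the choice of $m$,
\[
c_k/c_{k+2m}\le e^{4m(C_0+1)\ell_k}\le e^{m^2\ell_k/32}.
\]
Lemma \ref{lem:three} therefore gives
\[
c_{k+1}X(R_{k+1})\le e^{-\ell_k}\big(c_kX_{\tau_k}(R_k)+\Xi+F_\gamma\big).
\]
For $k\ge1$ the first term in the bracket is at most $\Xi$. For $k=0$, use
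\[
\gamma(t-\tau_0)\le e^{-\lambda\tau_0}\gamma(t)+\gamma(t_1)\chi_{\{t>t_1\}},\qquad e^{-\lambda\tau_0}=c_1 .
\]
This gives $X_{\tau_0}(R_0)\le c_1X(R_1)+\gamma(t_1)Y(r,t_1)$. Also $F_\gamma\le\gamma(t_1)F(2r)$. Hence $\Xi\le e^{-\ell_0}(2\Xi+\mathcal R_0)$, and so $\Xi\le\mathcal R_0$. With $\kappa=1+1/(4m)$ we conclude that
\[
Y(\kappa r,t_0)\le X(R_1)\le e^{(C_0+1)\ell_0}\mathcal R_0 .
\]
It remains to note that $\ell_0\le2\log(1/r)$ and $\lambda\le Cr^{-2}\log^2r$ for small $r$.
\end{proof}

\subsection{The lower bound for the cost}

Suppose that $y_0\equiv1$. Take $\psi\in C_c^\infty(B_r)$ with $\int\psi=1$ and $\|\psi\|_{C^{p+2}}\le Cr^{-d-p-2}$. Averaging the identity
\[
1=\E(y(t),\psi)-\E\int_0^t\big[(y,\Delta\psi)+(f,\psi)\big]ds
\]
over $t\in(0,1)$ gives
\begin{equation}\label{eq:init}
1\le Cr^{-d-p-2}\big(Y(r,0)+F(r)\big).
\end{equation}
If moreover $f=\chi_Gu$, then
\begin{equation}\label{eq:F}
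F(R)\le|G\cap B_R|^{1/2}\,\mathcal U,\qquad\mathcal U=\Big(\E\int_0^T\|u\|^2dt\Big)^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:neg}]
Let $u$ steer $1$ to zero at time $T$. Apply Proposition \ref{prop:key} with $t_0=0$ and $t_1=T$, noting that $Y(r,T)=0$. With \eqref{eq:init} and \eqref{eq:F}, this gives
\[
1\le r^{-C}\exp(CTr^{-2}\log^2r)\,|G\cap B_{2r}|\,\mathcal U^2
\]
for every small ball $B_{2r}\subset D$. Since $D$ is Lipschitz, for $x\in D$ and small $r$ the set $D\cap B_r(x)$ contains a ball of radius $r/C$. Applying the inequality to that ball and taking the supremum over $x$ proves \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $\nu(G)<\nu<2$, then $h(r)\le Lr^{-\nu}$ on $(0,1)$ for some $L$, and Theorem \ref{thm:pos} applies. Use it with time horizon $1$ and $E=[0,T]$. Its proof shows that the state vanishes by time $T$, so $\log N_T(G)\le CT^{-\nu/(2-\nu)}$ for $T\le1$.

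If $0<\nu<\nu(G)$, there are $r_n\to0$ with $h(r_n)\ge r_n^{-\nu}$. For $\nu>2$, \eqref{eq:lower} gives $N_T(G)=\infty$ for all $T$. For $\nu<2$, take $T_n=r_n^{2-\nu}\log^{-3}(1/r_n)$. Then \eqref{eq:lower} gives $\log N_{T_n}(G)\ge r_n^{-\nu}/2$ for large $n$, so the upper limit is at least $\nu/(2-\nu)$. Letting $\nu$ tend to $\min\{\nu(G),2\}$ in the two bounds completes the proof.
\end{proof}

\subsection{The critical exponent}

All balls $B_R$ are now centred at $x_0$.

\begin{proof}[Proof of Theorem \ref{thm:crit}]
\emph{Divergent integral.} Suppose that $u$ steers $1$ to zero at time $T$. For large $i$ put
\[
r_i=\kappa^{-i},\qquad H_i=H(2r_i),\qquad\lambda_i=C_*r_i^{-2}\log^2r_i .
\]
Then $\sum H_i/\lambda_i=\infty$. Since $\sum_{k\ge i}\lambda_k^{-1}\le C\lambda_i^{-1}$, summation by parts shows that $\sum(H_i-H_{i-1})/\lambda_i=\infty$. For large $n$, define
\[
t_n=0,\qquad t_i=t_{i-1}+\frac{H_i-H_{i-1}}{4\lambda_i}\quad(i>n).
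\]
Proposition \ref{prop:key}, \eqref{eq:F} and \eqref{eq:thin} give
\[
Y(r_{i-1},t_{i-1})\le r_i^{-C_*}e^{(H_i-H_{i-1})/4}\big(Y(r_i,t_i)+e^{-H_i/2}\mathcal U\big).
\]
Eventually $t_i\ge T$, and then $Y(r_i,t_i)=0$. Iterating, we obtain
\[
Y(r_n,0)\le\mathcal U\sum_{i>n}\kappa^{C_*i^2}e^{-H_i/4}.
\]
Since $H_i\ge\kappa^i/2$, both $Y(r_n,0)$ and $F(r_n)$ tend to zero faster than every power of $r_n$. This contradicts \eqref{eq:init}.

\emph{Convergent integral.} We replace Proposition \ref{prop:step} by a faster step. Here $U(t,s)=e^{(t-s)\Delta}$ is the Dirichlet heat semigroup of $D$. Let $r$ be small, $\ell\ge1$ and $\tau=r^2/\ell$. Shift time so that the step starts at $0$ from the state $g$, and put $\hat y(t)=e^{t\Delta}g$.

The Dirichlet heat equation in $B_4$ is null controllable from $B_4\setminus\overline{B_3}$ in any time $\theta\le1$, by a control that is linear in the data and has cost $e^{C/\theta}$; see \cite{FZ}. Take $\theta=1/\ell$ and rescale. We obtain a function $v$ on $(\tau,2\tau)\times B_{4r}$ that solves the heat equation in $B_{3r}$ and satisfies $v(\tau)=\hat y(\tau)$, $v(2\tau)=0$ and
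\[
\int_\tau^{2\tau}\big(\|\nabla v\|_{B_{4r}}^2+r^{-2}\|v\|_{B_{4r}}^2\big)dt\le e^{C\ell}\|\hat y(\tau)\|^2 .
\]
The same bound holds for $\hat y$, and $\|\hat y(\tau)\|_\Omega\le C\tau^{-d/4}\|g\|_*$.

Let $\zeta\in C_c^\infty(B_{3r})$ be a standard cutoff equal to $1$ on $B_{2r}$. The function $(1-\zeta)(2-t/\tau)\hat y+\zeta v$ goes from $\hat y(\tau)$ at time $\tau$ to $0$ at time $2\tau$. It solves the heat equation with the force
\[
f=-\tau^{-1}(1-\zeta)\hat y+(2\nabla\zeta\cdot\nabla+\Delta\zeta)\big((2-t/\tau)\hat y-v\big).
\]
This force is known at time $0$ and vanishes on $B_{2r}$. Its second term is supported in $B_{3r}$, where $\|\cdot\|_*\le Cr^{d/2}\|\cdot\|_\Omega$. Hence
\[
\Big(\int_\tau^{2\tau}\|f\|_*^2dt\Big)^{1/2}\le\tau^{-1/2}e^{C\ell}\|g\|_*,\qquad
U(3\tau,0)g+\int_\tau^{2\tau}U(3\tau,s)f\,ds=0 .
\]
In \eqref{eq:main}, use $u=P_{r^2}f$ on $(\tau,2\tau)$ and $u=0$ on the rest of $(0,3\tau)$. Then
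\[
y(3\tau)=(S-U)(3\tau,0)g+\int_\tau^{2\tau}\big[(S-U)(3\tau,s)u+U(3\tau,s)(P_{r^2}f-f)\big]ds .
\]
Provided $\tau\ge4(\sqrt d+2)^2r^4$, Lemmas \ref{lem:pert} and \ref{lem:P} give
\[
\|y(3\tau)\|_*\le e^{C\ell}\big(\sqrt\tau+(r^2/\sqrt\tau)^\mu\big)\|g\|_*\le e^{C_1\ell}r^\mu\|g\|_* .
\]
Choose $\ell=\mu(C_1+2)^{-1}\log(1/r)$, which is admissible for small $r$. Then $\|y(3\tau)\|_*\le e^{-2\ell}\|g\|_*$. The cubes of side $r^2$ on which $f\not\equiv0$ do not meet $B_r$. So Lemma \ref{lem:P}, \eqref{eq:thin} and $H(r)\ge1/r$ give
\[
\Big(\E\int_0^{3\tau}\|u\|^2dt\Big)^{1/2}\le e^{LH(r/L)}\|g\|_* .
\]

Now let $\ell_n$ be the value of $\ell$ for $r=2^{-n}$, and put $\hat H_n=LH(2^{-n}/L)$. For $n\ge n_0$, let stage $n$ consist of $\lceil\hat H_{n+1}/\ell_n\rceil$ consecutive steps with $r=2^{-n}$. The total duration is at most $C\sum_{n\ge n_0}4^{-n}n^{-2}\hat H_{n+1}$. By \eqref{eq:test}, this is less than $T$ for large $n_0$. For $n>n_0$, the state at the start of stage $n$ has $\|\cdot\|_*$ norm at most $e^{-2\hat H_n}\|y_0\|_*$. The control in that stage thus has norm at most $2e^{-\hat H_n}\|y_0\|_*$. These norms are summable, and the state reaches zero by continuity, as in Theorem \ref{thm:pos}.
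\end{proof}

\section{The Optimal Actuator Location Problem}\label{sec:act}

\subsection{Problem formulation}

In this section $A=I$ and $E=[0,T]$, and the lower order coefficients are arbitrary subject to \eqref{eq:M}. Fix $y_0$ and $\alpha\in(0,1)$, and let
\[
\Theta=\Big\{\theta\in L^\infty(D;[0,1]):\int_D\theta\,dx=\alpha|D|\Big\}.
\]
Let $N(\theta)$ be the infimum of $\E\int_0^T\|u\|^2dt$ over the controls for which \eqref{eq:main}, with $\chi_G$ replaced by $\sqrt\theta$, has $y(T)=0$. The classical problem minimizes $N(\chi_G)$ over $|G|=\alpha|D|$. The relaxed problem minimizes $N$ over $\Theta$. For a noise coefficient independent of $x$, the relaxed problem is solved in \cite{YZ}; see also \cite{YZ2}. That argument uses an observability inequality that is uniform over $\Theta$, which Theorem \ref{thm:neg} rules out here.

\begin{theorem}\label{thm:act}
The relaxed problem has a solution, and
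\[
\inf_{|G|=\alpha|D|}N(\chi_G)=\min_{\theta\in\Theta}N(\theta)<\infty .
\]
For a test equation with $y_0\equiv1$, however, $N(\chi_G)=\infty$ whenever $|G|=\alpha|D|$ and $|\partial G|=0$.
\end{theorem}

Thus measurable actuators approach the relaxed optimum, while every actuator of regular shape may have infinite cost. The last assertion follows at once from Theorem \ref{thm:neg}, because such a set misses a ball.

\subsection{Existence of a relaxed optimal location}

The trajectory $(1-t/T)S(t,0)y_0$ shows that the constant $\theta=\alpha$ has finite cost. So $N_*=\inf_\Theta N$ is finite. Take a minimizing sequence $(\theta_n,u_n)$ such that $\theta_n\to\theta^*\in\Theta$ weakly$^*$ and $\sqrt{\theta_n}u_n\to f^*$ weakly. The force $f^*$ steers $y_0$ to zero. For every $\phi\in L^2_\cF(0,T;L^2(D))$, passing to the limit in the Cauchy--Schwarz inequality gives
\[
\Big|\E\int_0^T(f^*,\phi)\,dt\Big|^2\le N_*\,\E\int_0^T\|\sqrt{\theta^*}\phi\|^2dt .
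\]
By the Riesz theorem, $f^*=\sqrt{\theta^*}u^*$ with $\E\int_0^T\|u^*\|^2dt\le N_*$. Hence $\theta^*$ is a minimizer.

\subsection{Absence of a relaxation gap}

\begin{lemma}\label{lem:early}
If a force $f\in L^2_\cF(0,T;L^2(D))$ gives $y(T)=0$, then
\[
2^n\|y(T-2^{-n})\|_\Omega^2\to0\qquad(n\to\infty).
\]
\end{lemma}

\begin{proof}
Put $m(\delta)=\|y(T-\delta)\|_\Omega$, which tends to $0$ with $\delta$. The drift terms other than $\Delta y$ are square integrable. So the mild formula gives
\[
\|y(t)-e^{\delta\Delta}y(t-\delta)\|_\Omega=o(\sqrt\delta)\qquad\text{for }t=T\text{ and }t=T-\delta .
\]
Since $e^{\delta\Delta}$ is symmetric,
\[
m(\delta)^2=\E\big(e^{\delta\Delta}y(T-\delta),y(T-2\delta)\big)+o(\sqrt\delta)m(\delta)\le o(\sqrt\delta)\big(m(2\delta)+m(\delta)\big).
\]
Thus $m(\delta)^2\le\frac18m(2\delta)^2+o(\delta)$, and the claim follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:act}]
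It remains to show that the classical infimum is at most $N_*$. Fix $\e\in(0,1)$ and a set $G_0$ satisfying \eqref{eq:dini} with $|G_0|\le\e\alpha|D|/2$. Put
\[
\theta=\max\{(1-\e)\theta^*+\e\alpha/2,\ \chi_{G_0}\},\qquad J(f)=\E\int_0^T\!\!\int_D\frac{f^2}\theta\,dx\,dt .
\]
Then $\e\alpha/2\le\theta\le1$, $\int_D\theta\le\alpha|D|$ and $J(f^*)\le N_*/(1-\e)$.

Let $y^*$ be the trajectory of $f^*$. Follow it until time $T-\delta$. Then follow
\[
\Big(1-\frac{2(t-T+\delta)}\delta\Big)S(t,T-\delta)y^*(T-\delta)
\]
until time $T'=T-\delta/2$, when the state is zero. The new piece adds at most $C(\e\alpha\delta)^{-1}\|y^*(T-\delta)\|_\Omega^2$ to $J$. By Lemma \ref{lem:early} we can fix $\delta$ so that the resulting force $f$, which vanishes after $T'$, has $J(f)\le N_*/(1-\e)+\e$.

Choose sets $G_0\subseteq G_n\subseteq D$ with $|G_n\cap Q|=\int_{Q\cap D}\theta$ for all $Q\in\mathcal Q_{1/n}$. Then $\chi_{G_n}\to\theta$ weakly$^*$. The controls $u_n=\chi_{G_n}f/\theta$ satisfy $\E\int_0^{T'}\|u_n\|^2dt\to J(f)$. For almost every time and sample point, $u_n\to f$ weakly in $L^2(D)$, hence strongly in $H^{-1}(D)$. By dominated convergence and the energy estimate, their states satisfy $\|y_n(T')\|_\Omega\to0$.

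Theorem \ref{thm:pos}, applied to $G_0$ on $[T',T]$, steers $y_n(T')$ to zero at a cost that tends to $0$. Enlarging $G_n$ to measure $\alpha|D|$ does not increase the cost. So the classical infimum is at most $N_*/(1-\e)+\e$. Let $\e\to0$.
\end{proof}

\appendix
\section{Appendix}

\subsection*{Sets of prescribed index}
Given $\nu>0$ and a large $n_1$, let
\[
G=D\cap\bigcup_{n\ge n_1}\ \bigcup_{x\in2^{-n}\Z^d}B_{\exp(-2^{\nu n})}(x).
\]
Its measure tends to $0$ as $n_1\to\infty$. For $x\in D$ and small $r$, the set $D\cap B_r(x)$ contains one of these balls with $2^{-n}\ge r/C$. So $h(r)\le Cr^{-\nu}$. Now take $x\in D$ with first coordinate in $\frac13+2^{-n_1}\Z$. Its distance from $2^{-n}\Z^d$ is at least $2^{-n}/3$, so $B_r(x)$ meets only generations with $2^{-n}\le6r$. Hence $h(r)\ge r^{-\nu}/C$ for small $r$, and $\nu(G)=\nu$.

\subsection*{Sets that thin out at rate $H$}
For each large $n$, choose at most $C4^{nd}$ equal balls in $D\setminus B_{2^{-n-1}}(x_0)$ whose measures add up to $2^{-n}e^{-H(2^{-n-1})}$. Place them so that every $B_{4^{-n}}(x)$ with $x\in D\setminus B_{2^{-n}}(x_0)$ contains one of them. This is possible because $D$ is Lipschitz and $H(r)\ge1/r$. The union of all these balls satisfies \eqref{eq:thin} with $L=4$.

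\subsection*{The sets $S_j$}
Let $I_n$ be the set of $t$ for which the fractional part of $2^nt$ lies in $[\frac12,\frac12+\frac1{4n^2})$. For $k>n$, each component of $I_n$ starts at a point of $2^{-k}\Z$. So $I_k$ occupies at most the fraction $1/(2k^2)$ of that component. Since $\sum_{k\ge2}1/(2k^2)<1/2$, the disjoint sets
\[
I_n^*=I_n\setminus\bigcup_{k>n}I_k
\]
have density at least $1/(8n^2)$. Each $I_n^*$ is $2^{-n}$-periodic. Split it into $2^{-n}$-periodic Borel sets $I_{n,j}$, $j\ge1$, in the proportions $6/(\pi^2j^2)$. Then $S_j=\bigcup_nI_{n,j}$ satisfies \eqref{eq:Sj}.

\end{document}
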